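\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\title{The space of embedded triply periodic minimal surfaces\\ of genus three is connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An embedded triply periodic minimal surface divides space into two labyrinths, and its genus per period cell is at least three. We prove that every such surface of genus three can be deformed, through embedded minimal surfaces of genus three, into the Schwarz P surface. No symmetry or nondegeneracy is assumed. Outside the Meeks family only finitely many surfaces share a flux lattice, and the only degenerate limits at the scale of the curvature are the catenoid and saddle towers with four or six ends. We also prove a conjecture of H.~Chen: a surface with a screw symmetry of order three or four that preserves its sides belongs to one of the families H, rPD, rGL, tP, CLP, tD, tG.
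\end{abstract}

\section{Introduction}

Block copolymer melts and mixtures of lipids with water often separate into two interwoven periodic labyrinths. The usual models for the wall between them are the P and D surfaces of Schwarz and the gyroid of Schoen. These minimal surfaces have genus three in a period cell, the least possible value. With one or two periods, the embedded minimal surfaces of lowest genus have largely been classified \cite{mpr,lm,prt}. With three periods the classification is open, and new families of genus three were found as recently as \cite{cw1,cw2}. A basic question is whether some surfaces of genus three cannot be reached by deforming the classical ones. We show that there are none.

A \emph{genus three surface} is a connected, properly embedded minimal surface $M\subset\R^3$ with a unit normal $\nu$, such that the translations preserving $(M,\nu)$ form a lattice $\Lambda$ of rank three and $M/\Lambda$ has genus three. Translates are identified. The Gauss map has degree two \cite{meeks}, so $M/\Lambda$ is a Riemann surface $C_P:\ w^2=P(z)$, where $z$ is the stereographic image of $\nu$, and $M$ is parametrized by
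\begin{equation}\label{Phi}
X=\re\int\Phi,\qquad \Phi=\big(1-z^2,\ i(1+z^2),\ 2z\big)\frac{dz}{w}.
\end{equation}
Here $P$ lies in the space $V\cong\C^9$ of polynomials of degree at most eight. Its roots are counted on the sphere, $\infty$ having multiplicity $8-\deg P$, and they are simple. The pair $(M,\nu)$ and the polynomial $P$ determine each other. We denote by $\cE\subset V$ the set of all genus three surfaces, with the topology of $V$.

For $\gamma\in H_1(C_P,\Z)$ write
\[ \int_\gamma\Phi=p(\gamma)+iF(\gamma). \]
The real vectors $p(\gamma)$ and $F(\gamma)$ are the period and the flux. Let $K=\ker p$. The group $L=F(K)$ is a lattice in $\R^3$, which we call the \emph{flux lattice}. We call $M$ a \emph{Meeks surface} if some translation preserves $M$ and reverses $\nu$. These surfaces form the family of \cite{meeks}, which contains P and D, but neither the gyroid nor the H surfaces of Schwarz. A \emph{saddle tower} is an embedded singly periodic minimal surface whose quotient has genus zero and Scherk ends, that is, ends asymptotic to flat half-cylinders.

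\begin{theorem}\label{t-main}
The space $\cE$ is path connected. Every genus three surface can be deformed within $\cE$ into the Schwarz P surface.
\end{theorem}

\begin{theorem}\label{t-finite}
\begin{enumerate}
\item For each lattice $L$, only finitely many non-Meeks surfaces in $\cE$ have flux lattice $L$.
\item A sequence of non-Meeks surfaces in $\cE$, scaled so that the largest principal curvature is one, has a subsequence that converges after translations to a genus three surface, a catenoid, or a saddle tower with four or six ends.
\end{enumerate}
\end{theorem}

With a symmetry one obtains a complete list. For $m\in\{3,4\}$ let $\Theta$ be the rotation by $2\pi/m$ about the vertical axis. Let $\cE_m\subset\cE$ consist of the surfaces invariant under an isometry with linear part $\Theta$ that preserves each side of the surface. Their flux lattices are $\Theta$-invariant. A $\Theta$-invariant lattice is \emph{primitive} if it is the sum of its horizontal and vertical sublattices, and \emph{centered} otherwise. Up to scaling and rotation about the axis, it is determined by this type and by the ratio $T$ of the lengths of its shortest vertical and shortest horizontal vectors. For each $m$ and each type we fix representatives $L_T=\operatorname{diag}(1,1,T)L_1$ whose shortest horizontal vectors have length one.

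\begin{theorem}\label{t-sym}
For $m\in\{3,4\}$ there is $T_m>0$ such that the surfaces in $\cE_m$ with flux lattice $L_T$ are exactly the following.
\begin{enumerate}
\item If $L_T$ is primitive and $m=3$, one H surface with its two normals.
\item If $L_T$ is primitive and $m=4$, one tP surface and one CLP surface.
\item If $L_T$ is centered and $T\le T_m$, rPD surfaces when $m=3$ and tD surfaces when $m=4$. There are two for $T<T_m$ and one for $T=T_m$.
\item If $L_T$ is centered and $T>T_m$, one non-Meeks surface with its two normals. It depends analytically on $T$. It tends to the surface of part 3 as $T\to T_m$, and to a saddle tower as $T\to\infty$. This arc is the family rGL when $m=3$ and the family tG when $m=4$.
\end{enumerate}
\end{theorem}

Earlier work joined particular families to the Meeks family. Chen and Weber did so for their family o$\Delta$ \cite{cw1} and for the H surfaces \cite{cw2}; we use the latter result. The deformations tG and rGL of the gyroid were found numerically in \cite{fhl} and constructed locally by Weyhaupt \cite{wey}. Chen \cite{chen} proved that they extend from tD and rPD to saddle towers. He conjectured that the known families are the only surfaces in $\cE_3$ and $\cE_4$ that also have a horizontal axis of order two. Theorem \ref{t-sym} proves this without assuming the horizontal axis. It does not cover screw motions that exchange the two sides. Local rigidity and bifurcation were studied in \cite{kps}, generic limits in \cite{efs}, and surfaces near catenoids and saddle towers were constructed in \cite{traizet,ct}.

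Our plan has a parallel in the work of Luo, Ren and Wei \cite{lrw} on two species lattices. There a derivative of the energy is harmonic in the lattice parameter, so the maximum principle moves the problem to the boundary of the parameter domain. A duality settles part of that boundary, and a series expansion treats the remaining singular point. Here the period condition is $\re\Pi=0$ for a holomorphic map $\Pi$, and the duality exchanges the two labyrinths. In minimal surface theory, the use of a proper and open flux map to reach the boundary is due to Meeks, P\'erez and Ros \cite{mpr}. P\'erez, Rodr\'iguez and Traizet \cite{prt} recovered properness by removing the known examples, and we do the same. The main new step is Lemma \ref{l-rigid}, which disposes of four kinds of limits at once, whatever the shape of the large flat regions of the surfaces.

Section 2 constructs $\Pi$. In Section 3 we list the degenerate limits and show that only Meeks surfaces occur near four of them. In Section 4 we show that the flux lattice degenerates at the other limits, and that near the symmetric tower with six ends it determines the surface. The theorems are proved in Section 5. Two computations needed only for Theorem \ref{t-sym} are in the appendix.

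\section{Derivation of $\Pi$}

From \eqref{Phi}, the metric, the principal curvatures $\pm\kappa$ and the flux form are
\begin{equation}\label{metric}
ds=\frac{(1+|z|^2)|dz|}{|P|^{1/2}},\qquad \kappa=\frac{2|P|^{1/2}}{(1+|z|^2)^2},\qquad \im\Phi=dX\times\nu .
\end{equation}
Multiplying $P$ by a positive number rescales the surface. We call $P$ \emph{normalized} if $\max\kappa=1$. The normalized polynomials form a compact subset of $V\setminus\{0\}$.

A subgroup of $H_1(C_P,\Z)$ is \emph{Lagrangian} if it equals its orthogonal complement for the intersection form. It is then a direct summand of rank three. For $\xi\in\R^3$ put $\omega_\xi=d(\xi\cdot X)$, and define a positive definite matrix $S$ by $\xi\cdot S\xi=\|\omega_\xi\|^2_{L^2(C_P)}$. Let $\Lambda^*$ be the dual lattice of $\Lambda$.

\begin{lemma}\label{l-K}
For $P\in\cE$ the group $K$ is Lagrangian. There is an isomorphism $\xi\mapsto\gamma_\xi$ from $\Lambda^*$ to $K$ such that
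\begin{equation}\label{dualK}
F(\gamma_\xi)=S\xi,\qquad \gamma_\xi\cdot c=\pm\,\xi\cdot p(c)\quad\text{for all }c\in H_1(C_P,\Z).
\end{equation}
In particular $L=S\Lambda^*$ is a lattice.
\end{lemma}

\begin{proof}
Since $M$ is connected, $p$ maps onto $\Lambda$. So $\omega_\xi$ has integer periods exactly when $\xi\in\Lambda^*$. Since $\Lambda$ preserves both sides of $M$, the surface $C_P$ bounds in $\R^3/\Lambda$, and Stokes' theorem gives $\int\omega_\xi\wedge\omega_{\xi'}=0$. Thus the $\omega_\xi$ form a three-dimensional isotropic subspace of $H^1(C_P,\R)$. Its annihilator $K$ is Lagrangian and consists of the Poincar\'e duals $\gamma_\xi$ of its integer classes. Finally $\xi'\cdot\im\Phi=*\omega_{\xi'}$, so with a suitable sign convention $\xi'\cdot F(\gamma_\xi)=\int\omega_\xi\wedge*\omega_{\xi'}=\xi'\cdot S\xi$.
\end{proof}

We use two general results. By the \emph{tube theorem} \cite{mr3}, a nonflat properly embedded minimal surface with $\kappa\le1$ has an embedded open tubular neighborhood of radius one. Hence a sequence of such surfaces through the origin has a subsequence that converges, smoothly on compact sets and with multiplicity one, to a properly embedded minimal surface. By the strong half-space theorem \cite{hm}, this limit is connected or is a union of parallel planes.

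Let $P_n\in\cE$ be normalized and $P_n\to P$. Objects belonging to $P_n$ carry the index $n$. Let $Z\subset S^2$ be the set of multiple roots of $P$. The part of the curve $w^2=P(z)$ over $S^2\setminus Z$ is connected, unless $P$ is a square, when it has two components exchanged by $w\mapsto-w$. Let $\Sigma$ be a component. It has finite total curvature, and by \eqref{metric} it is complete. Its compact subsets are identified with subsets of $C_{P_n}$ for large $n$, and on them $\Phi_n\to\Phi$.

\begin{lemma}\label{l-limit}
After translations and passage to a subsequence, the following hold.
\begin{enumerate}
\item $M_n$ converges to a connected nonflat surface $M$, and $\Lambda_n$ converges to a discrete group $\Gamma$. No sequence of nonzero vectors of $\Lambda_n$ tends to zero.
\item $X$ identifies $\Sigma$ with $M/\Gamma$, and $\Gamma$ is the group of all translations preserving $(M,\nu)$.
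\item A cycle of $\Sigma$ with zero period lies in $K_n$ for large $n$.
\item If $Z=\emptyset$, then $P\in\cE$, $K_n=K$ for large $n$, and $L_n\to L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place the image of a fixed point of $\Sigma$ at the origin. The limit $M$ contains the image of $\Sigma$, so it is nonflat and connected. The sets $\Lambda_n$ subconverge to a closed group $\Gamma$ that preserves $(M,\nu)$. If $\Gamma$ were not discrete, or if nonzero vectors of $\Lambda_n$ tended to zero, then $\Gamma$ would contain a line and $M$ would be flat. This proves part 1, and part 3 follows.

The periods of $\Sigma$ lie in $\Gamma$, so $X:\Sigma\to M/\Gamma$ is a local isometry. It is onto because $\Sigma$ is complete. If two points have the same image, the distance in $\R^3/\Lambda_n$ between the corresponding points of $C_{P_n}$ tends to zero. By the tube theorem so does their intrinsic distance, and the two points are equal. A translation preserving $(M,\nu)$ induces an automorphism of $\Sigma$ that preserves $z$ and $\Phi$, hence also $w$. So it lies in $\Gamma$, and part 2 is proved.

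If $Z=\emptyset$, then $\Sigma$ is compact and has no nonconstant harmonic function. Hence $\Gamma$ has rank three and $P\in\cE$. Part 3 gives $K\subset K_n$, and both groups are Lagrangian.
\end{proof}

A sequence as in Lemma \ref{l-limit} with $Z\neq\emptyset$ is called \emph{degenerating}. For such a sequence $\Sigma$ is not compact, so $\Gamma$ has rank at most two.

Let $\cW$ be the set of pairs $(P,\alpha)$, where $P\in V$ has simple roots and $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ is a basis of a Lagrangian subgroup of $H_1(C_P,\Z)$. It is a covering space of an open subset of $V$, hence a complex manifold of dimension nine. Define the holomorphic map
\begin{equation}\label{Pi}
\Pi:\cW\to\C^{3\times3},\qquad \Pi(P,\alpha)=\Big(\int_{\alpha_1}\Phi,\ \int_{\alpha_2}\Phi,\ \int_{\alpha_3}\Phi\Big).
\end{equation}
Let $\cM\subset\cW$ consist of the pairs with $P\in\cE$ and $\alpha$ a basis of $K$. On $\cM$ one has $\re\Pi=0$, and the columns of $\im\Pi$ are a basis of the flux lattice.

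\begin{lemma}\label{l-clopen}
The set $\cM$ is open and closed in $\{\re\Pi=0\}$. Its components are open in $\cM$ and path connected.
\end{lemma}

\begin{proof}
If $\re\Pi=0$, the periods are generated by three vectors. These span $\R^3$, since no $\xi\cdot X$ with $\xi\ne0$ is single valued. So $X$ immerses $C_P$ in a flat three-torus, and both vary continuously. Being an embedding is an open condition. Closedness follows from Lemma \ref{l-limit}.4. The last assertion holds because real analytic sets are locally path connected.
\end{proof}

\section{Duality property of $P$}

Define the \emph{dual} of $P\in V$ by
\begin{equation}\label{star}
P^*(z)=z^8\,\overline{P(-1/\bar z)} .
\end{equation}
This is an antilinear involution of $V$. Substitution in \eqref{Phi} shows that
\begin{equation}\label{sigma}
\sigma:C_P\to C_{P^*},\quad \sigma(z,w)=\Big(-\frac1{\bar z},-\frac{\bar w}{\bar z^4}\Big),\qquad\text{satisfies}\qquad \sigma^*\Phi=\overline{\Phi}.
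\end{equation}
So if $P$ represents $(M,\nu)$, then $P^*$ represents $(M,-\nu)$, and the two have the same flux lattice. A surface in $\cE$ is a Meeks surface exactly when $P=P^*$. The next lemma is Meeks' theorem \cite{meeks} in this notation.

\begin{lemma}\label{l-meeks}
The self-dual polynomials with simple roots form a path connected subset of $\cE$.
\end{lemma}

\begin{proof}
Their roots form four antipodal pairs, so they are the products $\prod_{j=1}^4 a_j\cdot(1-z^2,i(1+z^2),2z)$ with $a_j\in\R^3$ pairwise linearly independent. Such quadruples form the complement of a set of codimension two in $\R^{12}$, which is path connected. Along a path of self-dual polynomials the involution $\sigma$ varies continuously. It reverses the intersection form, so $\ker(1+\sigma_*)$ is Lagrangian, and $p$ vanishes on this group by \eqref{sigma}. A path starting at the P surface therefore lifts to $\{\re\Pi=0\}$, and the lift stays in $\cM$ by Lemma \ref{l-clopen}.
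\end{proof}

\begin{lemma}\label{l-list}
For a degenerating sequence one of the following holds.
\begin{itemize}
\item[(I)] $M$ is a helicoid, a Riemann example, a doubly periodic Scherk surface, or a Karcher--Meeks--Rosenberg (KMR) surface.
\item[(II)] $\Gamma=0$ and $M$ is a catenoid.
\item[(III)] $\Gamma=\Z v$, $M$ is a saddle tower, and $Z$ consists of three double roots (six ends) or four double roots (four ends).
\end{itemize}
In case (I) there is a vector $\tau$ such that
\begin{equation}\label{tau}
M+\tau=M,\qquad \nu(x+\tau)=-\nu(x),\qquad 2\tau\in\Gamma,\qquad \tau\cdot e\neq0\ \text{ for all }e\in Z,
\end{equation}
and every bounded Jacobi function on $\Sigma$ has the form $\xi\cdot\nu$.
\end{lemma}

\begin{proof}
By Lemmas \ref{l-K} and \ref{l-limit}.3, two cycles of $\Sigma$ with zero period have intersection number zero.

If $\Gamma=0$, this forces genus zero. The only nonflat complete embedded minimal surface of genus zero and finite total curvature is the catenoid \cite{lr}.

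Let $\Gamma=\Z v$. By \cite{mr2} the ends of $\Sigma$ are all Scherk ends, all planar, or all helicoidal. At a root $z=0$ of multiplicity $\mu$ the form $\Phi$ behaves like a multiple of $(1,i,2z)z^{-\mu/2}dz$, so these types correspond to $\mu=2,3,4$. Planar or helicoidal ends are parallel, and their normals alternate because $\Sigma$ separates. In those cases $Z=\{0,\infty\}$ after a rotation.
\begin{itemize}
\item If $\mu=4$, then $P=cz^4$. The only embedded associate of the catenoid with a nonzero period is the helicoid.
\item If $\mu=3$, then $\Sigma$ is a torus with two planar ends. A properly embedded minimal torus with finitely many planar ends in $\R^3/\Z v$ is a quotient of a Riemann example \cite{mpr}.
\item If $\mu=2$, a loop around an end has period $\pm v$, because the end is embedded. Adding multiples of this loop makes the period of any cycle zero and changes no intersection number. So $\Sigma$ has genus zero, which requires three or four double roots.
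\end{itemize}

Let $\Gamma$ have rank two. By \cite{mr1} all ends are Scherk ends. The top ends are parallel and even in number, with alternating normals, and so are the bottom ends. Hence $Z$ consists of one or two antipodal pairs of double roots. With two pairs $\Sigma$ has genus zero, and the only such doubly periodic surfaces are Scherk's \cite{lm}. With one pair $\Sigma$ is a torus with parallel ends, and the only such surfaces are the KMR surfaces \cite{prt}.

Each surface in (I) has a translation $\tau$ that reverses $\nu$. For the helicoid it is half the period. For Scherk's surface it carries a rhombus of the underlying checkerboard to a diagonal neighbor. For the Riemann and KMR surfaces, the Weierstrass data in \cite{mpr} and \cite[Section 3]{prt} satisfy $P=P^*$, and $\tau$ is induced by $\sigma$. Lemma \ref{l-limit}.2 gives $2\tau\in\Gamma$. If $x_k\in M$ and $\nu(x_k)\to e\in Z$, then $M-x_k$ subconverges to a union of planes normal to $e$. The points $0$ and $\tau$ carry opposite normals, so they lie on different planes. Thus $\tau\cdot e\ne0$.

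A bounded Jacobi function extends over the ends to a solution of $\Delta f+|\nabla\nu|^2f=0$ on the compactification of $\Sigma$. Montiel and Ros \cite{mor} proved that the solution space has dimension three if all branch values of $\nu$ lie on a great circle. Here either $\nu$ has degree one, or its branch values are two antipodal pairs. So the functions $\xi\cdot\nu$ are the only solutions.
\end{proof}

The self-duality of these limits passes to the approximating surfaces.

\begin{lemma}\label{l-rigid}
In case (I), $M_n$ is a Meeks surface for all large $n$.
\end{lemma}

\begin{proof}
Choose $\tau_n\to\tau$ with $2\tau_n\in\Lambda_n$. For $x\in M_n$ put
\[ d_n(x)=\dist(x,M_n+\tau_n),\qquad \epsilon_n=\max d_n . \]
We show that $\epsilon_n=0$ for large $n$. Then $M_n+\tau_n=M_n$, and this translation reverses the normal because $\tau$ does.

First note the following alternative for points $x_n\in M_n$, along subsequences. If $\nu(x_n)$ stays away from $Z$, then $M_n-x_n$ converges to a translate of $M$ or $-M$. If $\nu(x_n)\to e\in Z$, the limit is a union of planes normal to $e$. Indeed, a nonflat limit would contain a point with normal outside $Z$. It would then be a translate of $\pm M$, whose Gauss map omits $Z$.

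By this alternative and \eqref{tau} there are $\eta,c>0$ with the following property. Let
\[ A_n=\{x\in M_n:\dist(\nu(x),Z)\le\eta\},\qquad B_n=\{x\in M_n:\dist(\nu(x),Z)\ge\eta\}. \]
For large $n$ the common boundary of these sets is smooth, and
\begin{equation}\label{transv}
|\nu(y)\cdot\tau_n|\ge c\qquad\text{whenever } x\in A_n,\ y\in M_n,\ |y-x|\le3|\tau| .
\end{equation}
Since $\pm M$ is invariant under $\tau$, we also have $\max_{B_n}d_n\to0$.

\medskip
\noindent Claim. There is a constant $C$ such that $\epsilon_n\le C\max_{B_n}d_n$ for large $n$.
\medskip

For $x\in A_n$, let $0=t_0(x)<\dots<t_k(x)=2$ be the values $t\in[0,2]$ with $x+t\tau_n\in M_n$. By \eqref{transv}, $k$ is locally constant and the $t_j$ are smooth. The number $k$ is even because $2\tau_n$ preserves the sides of $M_n$. The function $u_n=t_{k/2}-1$ is $\Lambda_n$-periodic, and $x+u_n(x)\tau_n\in M_n-\tau_n=M_n+\tau_n$. So $d_n\le|\tau_n||u_n|$ on $A_n$.

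Suppose that $u_n$ has an interior local extremum at $x$. A neighborhood of $x$ in $M_n$, translated by $(1+u_n(x))\tau_n$, then touches $M_n$ from one side. By the maximum principle for minimal surfaces $u_n$ is constant near $x$. Each component of $A_n/\Lambda_n$ is compact with nonempty boundary, so $|u_n|$ attains its maximum on $\partial A_n$.

If $x_n\in\partial A_n$, then $M_n-x_n$ subconverges to a $\tau$-invariant surface that meets the line $\R\tau$ transversally. The intersection parameters of the limit are invariant under $t\mapsto t+1$, so $t_{k/2}(x_n)\to1$. Thus $u_n\to0$ uniformly on $\partial A_n$. By the tube theorem only one sheet of $M_n+\tau_n$ passes near a point of $\partial A_n$, and \eqref{transv} gives $|u_n|\le Cd_n$ there. As $\partial A_n\subset B_n$, the claim follows.

\medskip
In particular $\epsilon_n\to0$. Translation by $\tau_n$ exchanges $M_n$ and $M_n+\tau_n$, so each lies within $\epsilon_n$ of the other. By the tube theorem,
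\[ M_n+\tau_n=\{x+f_n(x)\nu(x):x\in M_n\} \]
for a $\Lambda_n$-periodic function $f_n$ with $d_n\le|f_n|\le\epsilon_n$. Since both surfaces are minimal, $f_n$ solves a linear elliptic equation whose coefficients tend to those of the Jacobi operator.

Suppose that $\epsilon_n>0$ along a subsequence. Center the surfaces at points of $B_n$ where $d_n\ge\epsilon_n/C$. By elliptic estimates $f_n/\epsilon_n$ subconverges to a bounded, $\Gamma$-periodic Jacobi function $f\not\equiv0$ on $M$ or $-M$. By Lemma \ref{l-list}, $f=\xi\cdot\nu$, and hence
\begin{equation}\label{odd}
f(x+\tau)=-f(x).
\end{equation}
On the other hand, for $x\in M_n$ the point $y=x+f_n(x)\nu(x)+\tau_n$ lies on $M_n$, and $y-f_n(x)\nu(x)=x+\tau_n$ lies on $M_n+\tau_n$. On compact sets $\nu(y)=-\nu(x)+o(1)$, so $f_n(y)=f_n(x)+o(\epsilon_n)$. In the limit $f(x+\tau)=f(x)$. With \eqref{odd} this gives $f\equiv0$, a contradiction.
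\end{proof}

\section{$\Pi$ near catenoids and saddle towers}

In cases (II) and (III) we find a proper subgroup $K_n'$ of $K_n$ on which the flux converges, and for which
\begin{equation}\label{gap}
\min\{|F(\gamma)|:\gamma\in K_n\setminus K_n'\}\to\infty .
\end{equation}

\begin{lemma}\label{l-cat}
In case (II) let $a\in K_n$ be the class of the neck. Then $F(a)$ has a nonzero limit, and \eqref{gap} holds with $K_n'=\Z a$.
\end{lemma}

\begin{proof}
Take the axis vertical, so that $P=cz^4$. The vector $F(a)$ tends to the flux of the catenoid, which is vertical and nonzero. Fix a small $\eta>0$. For large $n$, the part of $C_{P_n}$ over $\eta\le|z|\le1/\eta$ consists of two annuli close to pieces of catenoids. The rest consists of two surfaces $N_+$ and $N_-$, each a torus with two holes, on which $\nu=\pm e_3+O(\eta)$. Their boundary curves have class $\pm a$ and lift to closed curves near horizontal circles.

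Take a component of the preimage of $N_\pm$ in $M_n$, and fill each boundary curve with a disc of slope $O(\eta)$. The result is complete and has slope $O(\eta)$, so its vertical projection is a covering of the plane. Hence the component is a graph over the plane minus disjoint, nearly round discs.

Let $\gamma\in K_n$. Since $\gamma\cdot a=0$, we can write $\gamma=\gamma_+-\gamma_-$ with loops $\gamma_\pm\subset N_\pm$. These have a common period $\lambda$. The loop $\gamma_\pm$ lifts to a path in one of the graphs. Replace it by the path with the same endpoints that lies over a straight segment, with the shorter detour around each disc. This changes its class by a multiple of $a$, and the new path has length at most $3|\lambda|$. If $\lambda=0$ it follows that $\gamma\in\Z a$. In general, \eqref{metric} gives
\[ F(\gamma)=2\lambda\times e_3+O(\eta|\lambda|)+jF(a),\qquad j\in\Z . \]
The vector $\lambda$ has slope $O(\eta)$. Taking the component orthogonal to $F(a)$, we get $|F(\gamma)|\ge|\lambda|$ for small $\eta$ and large $n$. Since $\Gamma=0$, the shortest nonzero vector of $\Lambda_n$ tends to infinity.
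\end{proof}

In case (III) write $Z=\{\nu_1,\dots,\nu_k\}$ with $k\in\{3,4\}$. The $\nu_j$ are orthogonal to $v$. Over a small disc about $\nu_j$ the surface $C_{P_n}$ is an annulus whose modulus tends to infinity. Let $c_j$ be its core, oriented so that $p(c_j)\to v$. By \eqref{metric},
\begin{equation}\label{Rj}
R_j:=\int_{c_j}\Phi\ \longrightarrow\ v+i\,v\times\nu_j .
\end{equation}
The cycles $c_1,c_2,c_3$ surround three disjoint pairs of branch points, so they are a basis of a Lagrangian subgroup.

\begin{lemma}\label{l-tower}
In case (III) let $K_n'=\Z(c_1-c_2)+\Z(c_2-c_3)$.
\begin{enumerate}
\item For large $n$, $K_n'\subset K_n$, and \eqref{gap} holds.
\item $F(K_n')$ converges to the plane lattice generated by the sides of the triangle with vertices $v\times\nu_1$, $v\times\nu_2$, $v\times\nu_3$. This triangle is never obtuse, and it is a right triangle if $k=4$.
\item If $\beta$ completes $c_1-c_2,\ c_2-c_3$ to a basis of $K_n$, then for large $n$ the numbers $\beta\cdot c_j$ are all $1$ or all $-1$.
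\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion follows from Lemma \ref{l-limit}.3. Since $c_1\notin K_n$ and $K_n$ is Lagrangian, the group $\{\gamma\in K_n:\gamma\cdot c_1=0\}$ has rank two. It contains the direct summand $K_n'$, so it equals $K_n'$. If $\gamma_\xi\notin K_n'$, then $\omega_\xi$ has a nonzero integer period on $c_1$, and $\|\omega_\xi\|^2$ is at least the modulus of the annulus. Integration over a fixed compact piece of $\Sigma$ gives $\|\omega_\xi\|\ge c|\xi|$. By \eqref{dualK},
\[ |F(\gamma_\xi)|\ge\|\omega_\xi\|^2/|\xi|\ge c\|\omega_\xi\|, \]
and \eqref{gap} follows.

The convergence in part 2 follows from \eqref{Rj}, since three points of a circle are not collinear. If $k=4$, the four cycles bound a piece of $\Sigma$, so $\sum\pm c_j=0$. The periods show that each sign occurs twice. The fluxes then show that the $\nu_j$ are the vertices of a parallelogram. Being inscribed in a circle, it is a rectangle.

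Let $k=3$. If two of the $\nu_j$ are antipodal, the triangle is right. Otherwise the six ends leave in the six distinct directions $\pm v\times\nu_j$, because $w\mapsto-w$ acts as a point reflection. As one goes around the axis, the normals of the ends point alternately forward and backward. The ends with forward normal include one from each opposite pair, and the angles between consecutive ones are less than $\pi$. Their normals are $\nu_1,\nu_2,\nu_3$. So the triangle contains its circumcenter and is acute.

The $c_j$ have a common period, which tends to a generator of $\Gamma$. By Lemma \ref{l-limit}.1 it is not a proper multiple in $\Lambda_n$. So by \eqref{dualK} the map $\gamma\mapsto\gamma\cdot c_j$ from $K_n$ to $\Z$ is onto and independent of $j$. Its kernel is $K_n'$, which proves part 3.
\end{proof}

Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $L_n$. Lemmas \ref{l-limit}.4, \ref{l-cat} and \ref{l-tower} can be summarized as follows.
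\begin{equation}\label{minima}
\begin{array}{ll}
Z=\emptyset: & \lambda_1,\lambda_2,\lambda_3\text{ have finite positive limits;}\\
\text{case (II)}: & \lambda_1\text{ has a finite positive limit and }\lambda_2\to\infty;\\
\text{case (III)}: & \lambda_1,\lambda_2\text{ have finite positive limits and }\lambda_3\to\infty.
\end{array}
\end{equation}

The symmetry of a surface in $\cE_m$ acts by $z\mapsto\zeta z$, where $\zeta=e^{2\pi i/m}$, and preserves $z\,dz/w$. So it is $\rho(z,w)=(\zeta z,\zeta^2w)$. Conversely, whenever $\rho$ preserves $C_P$ it satisfies $\rho^*\Phi=\Theta\Phi$. Therefore
\begin{equation}\label{Vm}
\cE_m=\cE\cap V_m,\qquad V_m=\{p_-z^{4-m}+p_0z^4+p_+z^{4+m}\}.
\end{equation}

\begin{lemma}\label{l-unique}
Let $P_n\in\cE_3$ be a degenerating sequence whose limit $P_\infty$ has three double roots. For large $n$, the differential $d\Pi$ is invertible at the points of $\cM$ over $P_n$. If $\tilde P_n\in\cE$ are non-Meeks surfaces with the same flux lattices as $P_n$, then $\tilde P_n\in\{P_n,P_n^*\}$ for large $n$.
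\end{lemma}

\begin{proof}
We are in case (III). By symmetry $v$ is vertical and the $\nu_j$ form an equilateral triangle on the equator.

\emph{Step 1: coordinates.} A polynomial in $V$ near $P_\infty$ can be written as
\[ P=q(z)\prod_{j=1}^3\big((z-b_j)^2-t_j\big),\qquad \deg q\le2, \]
and $(q,b,t)$ are holomorphic coordinates. The $R_j$ are holomorphic near $P_\infty$. On $\{t=0\}$ they are given by residues:
\[ R_j=\pm2\pi i\,\frac{(1-b_j^2,\ i(1+b_j^2),\ 2b_j)}{\sqrt{q(b_j)}\,\prod_{l\ne j}(b_j-b_l)} . \]
Their directions determine the $b_j$, and then the $R_j$ determine the three values $q(b_j)$, hence $q$. So on $\{t=0\}$ the triple $(R_1,R_2,R_3)$ determines $P$ and is a local biholomorphism to the product of three cones $R_j\cdot R_j=0$.

By \eqref{Rj} the vectors $R_j(P_\infty)$ are a basis of $\C^3$. A tangent vector to the product of cones that leaves $y=(R_1-R_2,R_2-R_3)$ stationary has the form $(\xi,\xi,\xi)$ with $\xi\cdot R_j=0$ for all $j$, so it vanishes. Hence $(y,t)$ are holomorphic coordinates on $V$ near $P_\infty$.

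\emph{Step 2: the third column of $\Pi$.} Let $\beta$ be a class whose intersection numbers with the $c_j$ are all $1$ or all $-1$. A loop of $t_j$ around zero acts as the Dehn twist about $c_j$. We choose the sign of $\beta$ so that this adds $c_j$ to $\beta$. Put $t_j=e^{2\pi is_j}$ and continue $\beta$ as a function of $s$. The function $\int_\beta\Phi-\sum s_jR_j$ is single valued and grows at most logarithmically, so it extends to a holomorphic function $h$ near $P_\infty$. Thus
\begin{equation}\label{G}
\int_\beta\Phi=G_y(s):=\sum_{j=1}^3s_jR_j(y,t)+h(y,t).
\end{equation}
Two classes with the same intersection numbers with the $c_j$ differ by an integer combination of the $c_j$. So every such class is obtained from some choice of the logarithms $s_j$.

On the convex set $D_\ell=\{s:|s_j-i\ell|<\ell/2\text{ for all }j\}$ one has $\partial G_y/\partial s_j=R_j+O(\ell e^{-\pi\ell})$. For large $\ell$ and $y$ near $y(P_\infty)$, the derivative of $G_y$ is therefore uniformly close to a fixed invertible matrix, and $G_y$ is injective on $D_\ell$.

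\emph{Step 3: the position of $P_n$.} Complete $c_1-c_2,\ c_2-c_3$ to a basis of $K_n$ by a class $\beta_n$. By Lemma \ref{l-tower}.3 we may assume that it comes from a point $s$ as in Step 2. By symmetry the numbers $\im s_j$ have a common value $\ell_n\to\infty$. Adding an element of $K_n'$ to $\beta_n$, we make the differences $\re(s_j-s_l)$ bounded. The vertical component of the equation $\re G_y(s)=0$ gives $\re(s_1+s_2+s_3)=o(|s|)$. Hence
\begin{equation}\label{s}
s=i\ell_n(1,1,1)+o(\ell_n).
\end{equation}
Near this point $\Pi$ is the map $(y,s)\mapsto(y,G_y(s))$, so $d\Pi$ is invertible. This does not depend on the basis of $K_n$.

\emph{Step 4: the position of $\tilde P_n$.} It suffices to argue along subsequences. By Lemma \ref{l-rigid} and \eqref{minima}, the normalizations of $\tilde P_n$ degenerate as in case (III), and the scale factors have a finite positive limit. So the conclusions of Lemma \ref{l-tower} hold for $\tilde P_n$ itself. By \eqref{gap}, $F(\tilde K_n')=F(K_n')$ for large $n$, and the limit of these lattices is hexagonal.

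The two shortest sides of a non-obtuse triangle are a reduced basis of the lattice they generate. Hence the triangle of $\tilde P_n$ in Lemma \ref{l-tower}.2 is equilateral, and the limit has three double roots. A hexagonal lattice has twelve ordered pairs of shortest vectors at angle $2\pi/3$. All of them are obtained by renumbering the $\tilde c_j$ and changing the sign of $\tilde v$. So we may assume that $F(\tilde c_j-\tilde c_l)=F(c_j-c_l)$ for all $j,l$.

The triples $\tilde v\times\tilde\nu_j$ and $v\times\nu_j$ now have the same differences and sum to zero. So they are equal, and $\tilde v=\pm v$. By \eqref{sigma}, replacing $(\tilde P_n,\tilde c_j)$ by $(\tilde P_n^*,-\sigma_*\tilde c_j)$ keeps the fluxes and changes the sign of $\tilde v$. So we may assume that $\tilde v=v$. The limits \eqref{Rj} of the two sequences then agree. By Step 1, $\tilde P_n\to P_\infty$, and $y(\tilde P_n)=y(P_n)$.

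Let $\tilde\beta_n\in\tilde K_n$ have the same flux as $\beta_n$. It completes a basis of $\tilde K_n$, so $\pm\tilde\beta_n$ comes from a point $\tilde s$ as in Step 2, and $\pm G_y(\tilde s)=G_y(s)$. By \eqref{G}, $\pm\tilde s=s+o(\ell_n)$. The sign is $+$ because $\im\tilde s_j>0$. By \eqref{s} both points lie in $D_{\ell_n}$, so $\tilde s=s$ and $\tilde P_n=P_n$.
\end{proof}

\section{$\Pi$ on the whole of $\cM$}

\begin{lemma}\label{l-proper}
Let $(P_n,\alpha_n)\in\cM$, and suppose that $\im\Pi(P_n,\alpha_n)$ converges in $GL_3(\R)$. If no subsequence of the normalizations of $P_n$ degenerates, then $(P_n,\alpha_n)$ subconverges in $\cM$. This is always the case when the $P_n$ are non-Meeks.
\end{lemma}

\begin{proof}
Without degeneration, the normalizations and their flux lattices subconverge by Lemma \ref{l-limit}.4. The scale factors then have a finite positive limit. The bases $\alpha_n$ lie in the fixed group $K$ and have bounded flux, so only finitely many occur.

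For non-Meeks surfaces case (I) is excluded by Lemma \ref{l-rigid}. Cases (II) and (III) are excluded by \eqref{minima}, since $\lambda_3/\lambda_1$ is bounded.
\end{proof}

\begin{lemma}\label{l-open}
Every point of $\cM$ is isolated in its fiber of $\Pi$, and $\im\Pi:\cM\to GL_3(\R)$ is an open map.
\end{lemma}

\begin{proof}
Let $B\in GL_3(\R)$. By Lemma \ref{l-clopen}, $\cM\cap\Pi^{-1}(iB)$ is open and closed in $\Pi^{-1}(iB)$, so it is a complex analytic set. Suppose that it has an irreducible component $Y$ of positive dimension.

Choose complex linear coordinates on $V$ that are real on the self-dual polynomials. If an open subset of $Y$ consisted of Meeks surfaces, these holomorphic functions would be real there, hence locally constant. This is impossible because $\cW\to V$ is locally injective. So the non-Meeks surfaces are dense in $Y$, and $Y$ is compact by Lemma \ref{l-proper}. By the maximum principle the coordinates are constant on $Y$, which is again impossible.

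A holomorphic map between manifolds of the same dimension is open at an isolated point of a fiber. So, near a point of $\cM$ with $\Pi=iB$, the map $\Pi$ takes every value $iB'$ with $B'$ real and close to $B$. The points where it does so belong to $\cM$ by Lemma \ref{l-clopen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-finite}]
Let the columns of $B$ be a basis of $L$. The surfaces with flux lattice $L$ correspond to the points of $\cM\cap\Pi^{-1}(iB)$. This set is closed and discrete by Lemma \ref{l-open}, and its non-Meeks part is relatively compact by Lemma \ref{l-proper}. This proves part 1. Part 2 follows from Lemmas \ref{l-limit}, \ref{l-list} and \ref{l-rigid}.
\end{proof}

Up to similarity, the H surfaces are given by
\begin{equation}\label{H}
P=z(z^3-a)(1-az^3),\qquad 0<a<1 .
\end{equation}
They belong to $\cE_3$ and are not self-dual. Chen and Weber \cite{cw2} proved that they can be deformed, through embedded triply periodic minimal surfaces of genus three, into Meeks surfaces.

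\begin{proof}[Proof of Theorem \ref{t-main}]
By this result and Lemma \ref{l-meeks}, the Meeks surfaces and the H surfaces, with either normal, lie in one path component of $\cE$. The components of $\cM$ are path connected and their images cover $\cE$. So it suffices to show that each component $\mathcal C$ of $\cM$ contains a Meeks surface or an H surface.

Suppose that $\mathcal C$ contains no Meeks surface. Its image under $\im\Pi$ is closed in $GL_3(\R)$ by Lemma \ref{l-proper} and open by Lemma \ref{l-open}. So the image contains a component of $GL_3(\R)$. Every lattice has bases of both orientations, so every lattice is the flux lattice of a surface in $\mathcal C$.

Let $P_n$ be the normalizations of \eqref{H} with $a\to1$. Their limit has three double roots. Choose $\tilde P_n$ in $\mathcal C$ with the same flux lattice as $P_n$. By Lemma \ref{l-unique}, $\tilde P_n$ is an H surface for large $n$.
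\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sym}]
We need the behavior of $T$ at the boundary.

\medskip
\noindent Claim 1. Along a degenerating sequence in $\cE_m$, one has $T\to\infty$ in case (III), and $T\to0$ in cases (I) and (II).
\medskip

This is proved in the appendix. Fix $m$ and a type. Let the columns of $B_T=\operatorname{diag}(1,1,T)B_1$ be a basis of $L_T$. Then $\Theta B_T=B_TU$ for a matrix $U\in GL_3(\Z)$ independent of $T$. The set
\[ \cW_m=\{(P,\alpha)\in\cW:\ P\in V_m,\ \rho_*\alpha=\alpha U\} \]
is a complex manifold of dimension three. The map $\Pi$ sends it into the space of matrices $B$ with $\Theta B=BU$. This space also has dimension three, because $\Theta$ has distinct eigenvalues.

The surfaces of $\cE_m$ with flux lattice $L_T$ correspond to the solutions of $\Pi=iB_T$ in $\cM\cap\cW_m$. Each solution is isolated by Lemma \ref{l-open}, so it has a positive multiplicity, the local degree of $\Pi|_{\cW_m}$. By Claim 1 and Lemma \ref{l-proper}, the solutions stay in a compact set while $T$ stays in a compact subset of $(0,\infty)$. When $T$ varies slightly, a solution is replaced by nearby solutions of the same total multiplicity, and these lie in $\cM$ by Lemma \ref{l-clopen}. Hence the total multiplicity is finite and independent of $T$. Denote it by $d_{\rm p}$ for the primitive type and by $d_{\rm c}$ for the centered type.

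\medskip
\noindent Claim 2. $d_{\rm p}+d_{\rm c}\le4$.
\medskip

Let $m=3$ and $T\to\infty$. By Claim 1 the normalized solutions subconverge to polynomials of case (III), which in $V_3$ have three double roots. These are not self-dual, so the solutions are non-Meeks for large $T$. Lemma \ref{l-unique} then shows that each type has at most two solutions, each of multiplicity one. The case $m=4$ is treated in the appendix.

It remains to compare this count with the classical families. Up to scaling and rotation about the axis, the self-dual polynomials in $V_m$ with simple roots are those in the first four rows below.
\[
\begin{array}{lllll}
\text{family}&P&\text{range}&\text{type}&\text{limits at the two ends}\\ \hline
\text{rPD}&z^7+az^4-z&a\in\R&\text{centered}&\text{helicoid, catenoid}\\
\text{tD}&z^8+az^4+1&a<-2&\text{centered}&\text{helicoid, doubly periodic Scherk}\\
\text{CLP}&z^8+az^4+1&|a|<2&\text{primitive}&\text{doubly periodic Scherk, saddle tower}\\
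\text{tP}&z^8+az^4+1&a>2&\text{primitive}&\text{saddle tower, catenoid}\\
\text{H}&\eqref{H}&0<a<1&\text{primitive}&\text{catenoid, saddle tower}
\end{array}
\]
The types are those of the classical period lattices, and $L=S\Lambda^*$ has the same type as $\Lambda$. The limits are read from the residues of $z\,dz/w$.

By Claim 1, each of H, tP and CLP takes every value of $T$. Since $P\neq P^*$ for H, this gives two primitive solutions for each $m$ and $T$. On rPD and on tD, $T$ tends to zero at both ends. So it has a maximum $T_m$, and it takes each smaller value at least twice. With Claim 2 we get $d_{\rm p}=d_{\rm c}=2$. This proves parts 1 and 2, and part 3 for $T<T_m$. A point where $T=T_m$ is the limit of two distinct solutions with equal $T$. So it has multiplicity two and is the only solution.

For $T>T_m$ there is no self-dual centered solution. The solutions therefore form exactly one pair $P\ne P^*$, each of multiplicity one. By the inverse function theorem they are analytic in $T$. Their limit as $T\to T_m$ follows from compactness, and their limit as $T\to\infty$ from Claim 1. The families rGL and tG of \cite{chen} are continuous families in $\cE_3$ and $\cE_4$ that join rPD and tD to saddle towers. So they are centered and run through the whole arc just found.
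\end{proof}

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix}

\begin{proof}[Proof of Claim 1]
In cases (II) and (III), \eqref{gap} shows that $F(K_n')$ is $\Theta$-invariant for large $n$. So it is the vertical sublattice of $L_n$ in case (II) and the horizontal sublattice in case (III). The claim then follows from \eqref{gap}.

Consider case (I). A polynomial in $V_m$ with a multiple root either has a root of multiplicity at least four at $0$ or $\infty$, or has $m$ double roots. By the proof of Lemma \ref{l-list}, $M$ is a helicoid with $P=cz^4$ or a doubly periodic Scherk surface.

By symmetry $S=\operatorname{diag}(S_h,S_h,S_v)$. If $A$ is the area of $C_{P_n}$, then $2S_h+S_v=2A$ and $S_v\le A$, so $S_h\ge A/2$. Let $l_h$ and $l_v$ be the lengths of the shortest horizontal and vertical vectors of $\Lambda_n$. The sum of the horizontal and vertical sublattices has index at most three. So the corresponding lengths in $\Lambda_n^*$ are comparable to $1/l_h$ and $1/l_v$. By Lemma \ref{l-K},
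\begin{equation}\label{Tbound}
T\le C\,\frac{S_v}{A}\,\frac{l_h}{l_v}.
\end{equation}

For Scherk's surface, $\Gamma$ has rank two and is $\Theta$-invariant, hence horizontal. Then $l_v\to\infty$. Also $l_h$ is bounded, since $\lambda-\Theta\lambda$ is horizontal for every $\lambda\in\Lambda_n$. So $T\to0$.

For the helicoid, $P_n$ is self-dual by Lemma \ref{l-rigid}. In \eqref{Vm} we thus have $|p_-|=|p_+|=\epsilon^m$ with $\epsilon\to0$, and $p_0\to c\neq0$. For $|z|\le1$ the substitution $z=\epsilon u$ gives
\[ P_n=\epsilon^4u^{4-m}\big(e^{i\varphi}+(c+o(1))u^m\big), \]
and the roots in $u$ stay bounded and uniformly separated. The region $|z|\ge1$ is the same by duality. By \eqref{metric}, $A\ge C^{-1}\epsilon^{-2}$ and $C_{P_n}$ has diameter $O(1/\epsilon)$. Moreover $S_v$ is a constant multiple of the integral of $|z|^2/|P_n|$ over the plane, which is $O(|\log\epsilon|)$. By the diameter bound, $\Lambda_n$ is generated by vectors of length $O(1/\epsilon)$, so $l_h=O(1/\epsilon)$. Finally $l_v$ is bounded below by Lemma \ref{l-limit}.1. Now \eqref{Tbound} gives $T=O(\epsilon|\log\epsilon|)$.
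\end{proof}

\begin{proof}[Proof of Claim 2 for $m=4$]
Take $\Z^2$ as the horizontal sublattice for both types. We count together the solutions whose flux lattice has horizontal layers at distance $\theta$. These have $T=\theta$ in the primitive type and $T=2\theta$ in the centered type. Let $\theta\to\infty$.

By Claim 1 we are in case (III) with four double roots, and $F(K')=\Z^2$. By Lemma \ref{l-tower} the scale factors stay bounded above and below, and the vectors $v\times\nu_j$ are $(\pm\frac12,\pm\frac12,0)$. Choose $v$ pointing upward. Then $v$, the $\nu_j$ and the limits \eqref{Rj} are determined. Hence all solutions tend to a single polynomial $P_\infty=c(z^4+1)^2$.

Number the cycles so that $\rho_*c_j=c_{j+1}$. Near $P_\infty$ in $V_4$ put $t=p_0^2-4p_-p_+$. On $\{t=0\}$ the null vector $R_1$ is a local coordinate, as in Step 1 of Lemma \ref{l-unique}. The horizontal vector $y=R_1-R_2=(1-\Theta)R_1$ determines the horizontal part of $R_1$. Since the vertical part is not zero, $y$ determines it locally and holomorphically as well. So $(y,t)$ are coordinates on $V_4$ near $P_\infty$. All the solutions have the same $y$.

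Complete a basis of $K'$ to a basis of $K$ by a class $\beta$, with the sign chosen as in Step 2 of Lemma \ref{l-unique}. Modulo $K'$, the classes with the same intersection numbers with the $c_j$ are $\beta+\Z c_1$. A loop of $t$ around zero adds $c_1+c_2+c_3+c_4\equiv4c_1$. The third component $\Phi_3$ of $\Phi$ has zero integral over $K'$. So, as in \eqref{G}, every solution satisfies one of the four equations
\begin{equation}\label{four}
\int_\beta\Phi_3=(4s+j)\,r(t)+h(t)=i\theta,\qquad t=e^{2\pi is},\quad j\in\{0,1,2,3\},
\end{equation}
where $r$ and $h$ are fixed holomorphic functions and $r(0)=|v|$. The right side is $i\theta$ rather than $-i\theta$ because $\im s>0$.

Since $t\to0$, \eqref{four} gives $s=i\ell+o(\ell)$ with $\ell=\theta/(4|v|)$. On the disc $|s-i\ell|<\ell/2$, the derivative in $s$ of $(4s+j)r+h$ is $4|v|+o(1)$. Hence each $j$ gives at most one solution. The functions $y$ and $\int_\beta\Phi_3$ are linear in $\Pi$ and have independent differentials, so this solution has multiplicity one. Thus $d_{\rm p}+d_{\rm c}\le4$.
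\end{proof}

\end{document}
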